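\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb,mathtools}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\hypersetup{colorlinks=true,allcolors=blue}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Discrete restriction on average]{Bourgain's Discrete Restriction Conjecture\\ on Average over the Eigenvalue}
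\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In dual form, Bourgain's discrete restriction conjecture predicts that eigenfunctions of $-\Delta$ on $\T^d$, $d\ge3$, with eigenvalue $4\pi^2 n$ satisfy the trace inequality
\begin{equation*}
  \int |u|^2 |f| \dd x \lesssim_\epsilon n^\epsilon \|f\|_{L^{d/2}} \int |u|^2 \dd x .
\end{equation*}
Decoupling gives this with $\frac{d+1}2$ in place of $\frac d2$. We reach the conjectured exponent in every dimension, for almost all eigenvalues: given $f\in L^{d/2}$, the inequality holds on the whole eigenspace for all but $O(N^{1-\epsilon})$ integers $n\le N$. The exceptional set may depend on $f$. The factor $n^\epsilon$ can be dropped if $f$ has any positive Sobolev regularity. The exponent $\frac d2$ is optimal, and there is no such result for measures which are only assumed to be upper regular of dimension slightly above $d-2$.

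The proof reduces the sphere modulo a random prime, and relies on a new large sieve inequality for the von Neumann entropy.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Trace inequalities and discrete restriction}

Let $d\ge 3$ and $\T^d=\R^d/\Z^d$, and write $e(t)=e^{2\pi i t}$. For an integer $n\ge0$, the eigenspace of $-\Delta$ with eigenvalue $4\pi^2n$ is
\begin{equation*}
  E_n=\operatorname{span}\{e(k\cdot x): k\in\Z^d,\ |k|^2=n\}.
\end{equation*}
We call $\nu(n)$ its dimension and $\Pi_n$ the orthogonal projector onto it. The \emph{trace constant} of a positive measure $\mu$ on $E_n$ is the least number $\CC_\mu(n)\ge0$ such that
\begin{equation*}
  \int_{\T^d}|u|^2\dd\mu\le \CC_\mu(n)\int_{\T^d}|u|^2\dd x,\qquad \forall u\in E_n .
\end{equation*}
If $\dd\mu=f\dd x$ with $f\geq 0$, we denote it by $\CC_f(n)$. It is the operator norm of $\Pi_nf\Pi_n$.

Bourgain \cite{Bou93a} conjectured that $\|u\|_{L^{2d/(d-2)}}\lesssim_\epsilon n^\epsilon\|u\|_{L^2}$ for $n\ge1$ and $u\in E_n$. By duality, this is the statement
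\begin{equation}\label{eq:conj}
  \CC_f(n)\lesssim_\epsilon n^\epsilon\|f\|_{L^{d/2}} .
\end{equation}
He also conjectured that there is no loss if $f\in L^r$ with $r>\frac d2$. The latter is Question (5) in the list of Burq, Germain, Sorella and Zhu \cite[Section 2.2]{BGSZ}, whose paper is the starting point of this one. Our purpose is to prove \eqref{eq:conj} on average over $n$.

\subsection{State of the art}

For $d\ge3$, the following is known.
\begin{itemize}
  \item The bound $\CC_f(n)\lesssim_\epsilon n^\epsilon\|f\|_{L^r}$ holds for $r\ge\frac{d+1}2$, by the decoupling theorem of Bourgain and Demeter \cite{BD15}.
  \item For $1\le r\le \frac d2$, the conjecture predicts $\CC_f(n)\lesssim_\epsilon n^{\frac d{2r}-1+\epsilon}\|f\|_{L^r}$. This holds for $r\le\frac{d-1}2$ \cite{Bou93a,BD13,BD15}. Pezzi \cite{Pez} removed the $\epsilon$ for $d\geq 5$ and $r<\frac d4$.
  \item The trace constants are bounded in $n$ if $f\in W^{s,\frac{d+1}2}$ for some $s>0$ \cite{BGSZ}.
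\end{itemize}
At the critical exponent $r=\frac d2$, interpolation between the first two results loses a factor $n^{\frac1{2d}}$.

On $\T^2$, uniform $L^p$ bounds are due to Zygmund \cite{Zyg} for $p=4$ and to Xie and Zhang \cite{XZ} for $p<6$. A recent preprint of Zhang and Zhang \cite{ZZ} derives them for all finite $p$ from Vojta's height inequality, which is not used here.

\subsection{Broader context}

Many results on eigenfunctions hold along a density one subsequence of a given orthonormal basis; see for instance \cite{HR} for the torus. Such a result may discard functions from every eigenspace. We average only over the eigenvalue, and in each eigenspace we keep the eigenfunction which is worst for $f$.

Our main estimate bounds the number of possible exceptions to \eqref{eq:conj}, much as a zero density estimate does for the Riemann hypothesis. It can also be read as a bound for orthonormal systems. Such bounds have been studied for spectral clusters of unit width \cite{FS} and for the periodic Schr\"odinger equation \cite{Nak,HaRo}.

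\subsection{Necessary conditions}

Averaging over $n$ does not move the critical exponent. Nor does it allow one to replace $L^{d/2}$ by a dimensional condition. A measure is \emph{upper $\alpha$-regular} if every ball of radius $\varrho$ has mass $\lesssim\varrho^\alpha$.

\begin{proposition}\label{prop:necessary}
  Let $d\ge3$.
  \begin{enumerate}[label=(\roman*)]
    \item If $1\le r<\frac d2$, there are $s,c>0$ and $0\le f\in W^{s,r}(\T^d)$ such that
    \begin{equation*}
      \CC_f(n)\gtrsim \nu(n)\,n^{1-\frac d2+c},\qquad\forall n\ge1 .
    \end{equation*}
    \item If $0<\alpha<\frac{d(d-2)}{d-1}$, the same lower bound holds, for some $c>0$, for the trace constants of an upper $\alpha$-regular probability measure.
  \end{enumerate}
\end{proposition}

Since $\sum_{n\le N}\nu(n)\sim N^{d/2}$, the average of these constants over $n\le N$ is $\gtrsim N^c$. Since $\frac{d(d-2)}{d-1}>d-2$, part (ii) answers Question (6) of \cite{BGSZ} in the negative, even in averaged form.

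\subsection{Sufficient conditions}

\subsubsection{Lebesgue integrability}

The main result is that \eqref{eq:conj} holds in $d$-th power mean.

\begin{theorem}[The conjecture on average]\label{thm:mean}
  Let $d\ge3$ and $\epsilon>0$. For all $N\ge1$ and all $0\le f\in L^{d/2}(\T^d)$,
  \begin{equation*}
    \biggl(\frac1N\sum_{n=1}^N\CC_f(n)^d\biggr)^{1/d}\lesssim_{\epsilon}N^\epsilon\|f\|_{L^{d/2}} .
  \end{equation*}
  In particular, if $\epsilon<1$, then $\CC_f(n)\le n^\epsilon\|f\|_{L^{d/2}}$ for all but $O_\epsilon(N^{1-\epsilon})$ integers $n\le N$.
\end{theorem}

This follows from a finer statement, which counts exceptions with multiplicity and covers all exponents between the conjectured one and that of decoupling. Let $\cN_N(f,K)$ be the number of eigenvalues larger than $K$ of the operator
\begin{equation*}
  T_N(f)=\sum_{n=1}^N\Pi_nf\Pi_n .
\end{equation*}
It is at least the number of $n\in[1,N]$ for which $\CC_f(n)>K$.

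\begin{theorem}[Density of exceptions]\label{thm:density}
  Let $d\ge3$, $\frac d2\le r\le\frac{d+1}2$ and $\epsilon>0$. If $N\ge N_0(d,\epsilon)$, $f\ge0$ and $\|f\|_{L^r}\le1$, then
  \begin{equation*}
    \cN_N(f,K)\le N^{1+\frac d2-r+\epsilon}K^{-2r},\qquad\forall K\ge N^\epsilon .
  \end{equation*}
\end{theorem}

Both theorems are proved in Section~\ref{sec:lebesgue}. One has to count orthonormal eigenfunctions which put mass $\theta$ on a given small set. When $\theta\le N^{-1/2}$, the circle method suffices. For larger $\theta$, we replace the equation $|k|^2=n$ by a congruence modulo a prime $q\approx\theta^{-1}$. For most $q$, this forces the restrictions of the extremal eigenfunctions to a typical coset of $q^{-1}\Z^d$ to lie close to a space of small dimension. The entropy inequality of Section~\ref{sec:sieve} shows that a large orthonormal family cannot behave in this way.

These theorems do not settle the conjecture itself, because the exceptional set depends on $f$ and we do not show that it is empty.

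\subsubsection{Sobolev regularity}

Any amount of smoothness removes the loss. Outside a sparse set of eigenvalues, this lowers the exponent $\frac{d+1}2$ of \cite{BGSZ} to the critical one.

\begin{theorem}[Uniform trace inequality]\label{thm:sobolev}
  Let $d\ge3$, $0<s<1$ and $0\le f\in W^{s,\frac d2}(\T^d)$. There is a set $\mathcal E\subset\NN$ with $\#(\mathcal E\cap[1,N])\lesssim_s N^{1-s/3}$ for all $N\geq 1$, such that
  \begin{equation*}
    \int_{\T^d}|u|^2f\dd x\lesssim_s\|f\|_{W^{s,d/2}}\int_{\T^d}|u|^2\dd x,\qquad\forall n\notin\mathcal E,\ \forall u\in E_n .
  \end{equation*}
\end{theorem}

The proof is in Section~\ref{sec:sobolev}.

\subsection{Notations}

\begin{itemize}
  \item The constants in $\lesssim$, $\gtrsim$, $\sim$ and $O(\cdot)$ may depend on $d$ and on the parameters shown as subscripts. In Proposition~\ref{prop:necessary} and its proof they also depend on the example.
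  \item For a closed subgroup $G\subset\T^d$, we write $A_Gg(x)$ for the mean of $g$ over $x+G$. We set $G_q=q^{-1}\Z^d/\Z^d$ and $A_q=A_{G_q}$. Thus $A_q$ keeps the frequencies in $q\Z^d$ and deletes the others.
  \item Given $Q\ge2$, the symbol $\E_q$ is the average over the primes $q\in(Q,2Q]$.
  \item We fix an even function $\chi\in C_c^\infty(-2,2)$ with $\one_{[-1,1]}\le\chi\le1$.
\end{itemize}

\section{Perspectives}

\subsection{Implications of the averaged trace inequality}

\subsubsection{Orthonormal systems}

Let $u_1,\dots,u_m$ be orthonormal, each belonging to one of $E_1,\dots,E_N$. If $m\ge N$, then their mean density obeys the bound conjectured for a single eigenfunction:
\begin{equation*}
  \biggl\|\frac1m\sum_{j=1}^m|u_j|^2\biggr\|_{L^{\frac d{d-2}}}\lesssim_\epsilon N^\epsilon .
\end{equation*}
Indeed, if $f\ge0$, $\|f\|_{L^{d/2}}\le1$ and $N$ is large, Theorem~\ref{thm:density} gives
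\begin{equation*}
  \sum_j\int|u_j|^2f\dd x=\sum_j\langle T_N(f)u_j,u_j\rangle\le mN^\epsilon+\int_{N^\epsilon}^\infty\cN_N(f,K)\dd K\le 2mN^\epsilon .
\end{equation*}
For comparison, the full system of such eigenfunctions has $\sim N^{d/2}$ elements.

\subsubsection{The Schr\"odinger equation}

Let $f\ne0$ be as in Theorem~\ref{thm:sobolev}. The function $\min(f,1)$ lies in $W^{\frac{sd}{d+1},\frac{d+1}2}$, so the observability inequality holds for it, and hence for $f$, by \cite[Theorem 8.1]{BGSZ}. Parseval's identity in time then gives
\begin{equation*}
  \int_0^1\int_{\T^d}|e^{it\Delta/(2\pi)}u_0|^2f\dd x\dd t\sim_f\|u_0\|_{L^2}^2
\end{equation*}
whenever $\Pi_nu_0=0$ for all $n\in\mathcal E$.

\subsubsection{Resolvent estimates}

Bourgain, Shao, Sogge and Yao \cite{BSSY} studied how close to the spectrum the resolvent on $\T^d$ maps $L^{\frac{2d}{d+2}}$ to $L^{\frac{2d}{d-2}}$ uniformly. In the weighted form used in perturbation theory, and on average, one can go down to the eigenvalue spacing:
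\begin{equation*}
  \frac1N\int_0^N\Bigl\|f^{1/2}\Bigl(-\frac{\Delta}{4\pi^2}-z-i\Bigr)^{-1}f^{1/2}\Bigr\|_{L^2\to L^2}^d\dd z\lesssim_\epsilon N^\epsilon\|f\|^d_{L^{d/2}} .
\end{equation*}
The eigenspaces with $n\le2N$ contribute at most $\sum_{n\le2N}\CC_f(n)/|n-z-i|$ to the norm, and this is handled by Young's inequality and Theorem~\ref{thm:mean}. The others contribute $O(\|f\|_{L^{d/2}})$, by the embedding $H^1\subset L^{\frac{2d}{d-2}}$.

\subsection{Open questions}

\begin{enumerate}
  \item If $f\in L^r$ with $r>\frac d2$, is $\CC_f(n)$ bounded along a set of density one?
  \item Can the exceptional set in Theorem~\ref{thm:mean} be chosen independently of $f$?
  \item Does Theorem~\ref{thm:mean} hold for moments of every order? This is equivalent to \eqref{eq:conj}.
\end{enumerate}

\section{Preliminaries}

\subsection{Counting eigenvalues}

For a compact self-adjoint operator $X$ and $\theta>0$, let $\cN(X,\theta)$ be the number of eigenvalues of $X$ larger than $\theta$, with multiplicity. The min-max principle gives
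\begin{gather}
  \cN(X+Y,\theta+\theta')\le\cN(X,\theta)+\cN(Y,\theta'),\label{eq:weyl}\\
  X\le Y+\theta'\quad\Longrightarrow\quad\cN(X,\theta+\theta')\le\cN(Y,\theta)\le\theta^{-2}\|Y\|_\HS^2 ,\label{eq:HS}
\end{gather}
where $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm. If $P$ is an orthogonal projector of finite rank and $V\ge0$ is bounded, then $PVP$ and $V^{1/2}PV^{1/2}$ have the same nonzero eigenvalues.

\subsection{Some matrix inequalities}

The relative entropy of two positive definite matrices is
\begin{equation*}
  D(X\|Y)=\tr X(\log X-\log Y).
\end{equation*}
We need the following classical facts, for which see \cite{Car}.
\begin{enumerate}[label=(M\arabic*)]
  \item\label{M1} The function $D$ is jointly convex \cite{Lin}, and $D(X\|Y)\ge0$ if $\tr X=\tr Y$.
  \item\label{M2} If $X\le cY$, then $D(X\|Y)\le(\log c)\tr X$, because the logarithm is operator monotone.
  \item\label{M3} On Hermitian matrices, $\tr X_+=\max_{0\le P\le1}\tr PX$ is monotone and subadditive.
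\end{enumerate}
We also use the pinching argument of quantum information theory \cite{Hay}. Let $P_1,\dots,P_J$ be orthogonal projectors with sum $1$, and let $X'=\sum_jP_jXP_j$. Then $X'$ is the average of the matrices $U^lXU^{-l}$ over $0\le l<J$, where $U=\sum_je(j/J)P_j$. Hence $X\le JX'$. Moreover $\tr X\log X'=\tr X'\log X'$, so that \ref{M1} and \ref{M2} give
\begin{equation}\label{eq:pinching}
  0\le\tr X\log X-\tr X'\log X'\le(\log J)\tr X .
\end{equation}

\subsection{Some results on exponential sums}

The next theorem is obtained from \cite[Theorem 2.2]{BD15} by rescaling and letting the radius of the ball of integration tend to infinity.

\begin{theorem}[Bourgain--Demeter]\label{thm:BD}
  Let $2\le j\le d$. Suppose that the Fourier support of $u$ lies on a sphere of radius $\varrho$ inside a $j$-dimensional affine subspace of $\R^d$. Then, for all $\eta>0$,
  \begin{equation*}
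    \|u\|_{L^{\frac{2(j+1)}{j-1}}(\T^d)}\lesssim_\eta(1+\varrho)^\eta\|u\|_{L^2(\T^d)} .
  \end{equation*}
\end{theorem}

Next, consider the Weyl sum
\begin{equation*}
  W(t,x)=\sum_{k\in\Z^d}\chi_N(k)\,e(t|k|^2+k\cdot x),\qquad\chi_N(k)=\prod_{i=1}^d\chi(k_i/\sqrt N).
\end{equation*}

\begin{lemma}[Bourgain {\cite[Lemma 3.18]{Bou93b}}]\label{lem:weyl}
  If $a,q$ are coprime, $1\le q\le\sqrt N$ and $|qt-a|<N^{-1/2}$, then for all $x$,
  \begin{equation*}
    |W(t,x)|^2\lesssim\Bigl(\frac N{\max(q,N|qt-a|)}\Bigr)^{d}.
  \end{equation*}
\end{lemma}

Finally, we record the observation behind Gallagher's larger sieve \cite{Gal}. Let $Q,H\ge2$. A nonzero integer $h$ with $|h|\le H$ has at most $\log H/\log Q$ prime factors above $Q$, whereas $(Q,2Q]$ contains $\gtrsim Q/\log Q$ primes. Therefore
\begin{equation}\label{eq:primes}
  \E_q\one_{q\mid h}\lesssim\frac{\log H}Q,\qquad0<|h|\le H .
\end{equation}

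\section{Necessary conditions for the trace inequality}

\begin{proof}[Proof of Proposition~\ref{prop:necessary}]
  We may assume $\nu(n)>0$. In both cases we test on $\varphi(x)=\sum_{|k|^2=n}e(k\cdot x)$, for which $\|\varphi\|_{L^2}^2=\nu(n)$. If $|y|\le\frac1{8\sqrt n}$, each term of $\varphi(y)$ has real part at least $2^{-1/2}$.

  (i) Choose $2<\gamma<\frac dr$ and let $f(x)=|x|^{-\gamma}$, where $|x|$ is the distance to $0$ in $\T^d$. Then $f\in W^{s,r}$ for small $s>0$. Integrating $|\varphi|^2f$ over the ball of radius $\frac1{8\sqrt n}$ gives $\CC_f(n)\gtrsim\nu(n)n^{\frac{\gamma-d}2}$.

  (ii) For a prime $q$, let $\ell=q^{d/\alpha}\ge q$, and let $\mu_q$ be the normalized Lebesgue measure on the $\frac1{8\ell}$-neighborhood of $G_q$. A ball of radius $\varrho$ has mass $\lesssim\ell^{-\alpha}(\varrho\ell)^d$ if $\varrho\le\ell^{-1}$, mass $\lesssim\ell^{-\alpha}$ if $\ell^{-1}\le\varrho\le q^{-1}$, and mass $\lesssim\varrho^d$ if $\varrho\geq q^{-1}$. So $\mu_q$ is upper $\alpha$-regular, uniformly in $q$.

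  The frequencies of $\varphi$ occupy at most $2q^{d-1}$ classes modulo $q$. If $n\le\ell^2$ and $|y|\le\frac1{8\ell}$, the Cauchy--Schwarz inequality gives
  \begin{equation*}
    A_q|\varphi|^2(y)=\sum_{c\in\F_q^d}\biggl|\sum_{|k|^2=n,\ k\equiv c}e(k\cdot y)\biggr|^2\ge\frac{|\varphi(y)|^2}{2q^{d-1}}\ge\frac{\nu(n)^2}{4q^{d-1}} .
  \end{equation*}
  Thus $\CC_{\mu_q}(n)\ge\frac14\nu(n)q^{1-d}$ as soon as $q\ge n^{\frac\alpha{2d}}$. Pick primes $q_j\in(2^j,2^{j+1}]$, and let $\mu$ be the normalization of $\sum_{j\ge1}j^{-2}\mu_{q_j}$. Using the least $j$ with $2^j\ge n^{\frac\alpha{2d}}$, we find
  \begin{equation*}
    \CC_\mu(n)\gtrsim\nu(n)\,n^{-\frac{\alpha(d-1)}{2d}}(\log2n)^{-2}.
  \end{equation*}
  The hypothesis on $\alpha$ says exactly that $\frac{\alpha(d-1)}{2d}<\frac d2-1$.
\end{proof}

\section{A large sieve inequality for the entropy}\label{sec:sieve}

If $\sigma$ is a continuous function on $\T^d$ with values in the positive semidefinite $m\times m$ matrices, set
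\begin{equation*}
  S(\sigma)=-\int_{\T^d}\tr(\sigma\log\sigma)\dd x,\qquad\bar\sigma=\int_{\T^d}\sigma\dd x .
\end{equation*}
By concavity, $S(\sigma)\le S(A_q\sigma)\le S(\bar\sigma)$. The next theorem says that, if $\sigma$ has degree $\Lambda$, a typical prime of size $\Lambda^\beta$ already achieves a proportion $\beta$ of the total increase. In this section any $d\ge1$ is allowed.

\begin{theorem}\label{thm:sieve}
  Let $\Lambda\ge20$. Assume that the entries of $\sigma\geq 0$ are trigonometric polynomials of degree at most $\Lambda$ in each variable, and that $\tr\bar\sigma=1$. If $0\le\beta\le1$ and $Q\ge\max(2,\Lambda^\beta)$, then
  \begin{equation}\label{eq:sieve}
    \E_qS(A_q\sigma)-S(\sigma)\ge\beta\bigl(S(\bar\sigma)-S(\sigma)\bigr)-O\bigl(\log\log(m\Lambda)\bigr).
  \end{equation}
\end{theorem}

\begin{proof}
  By continuity we may assume that $\sigma$ is positive definite everywhere. Put $\cL=\log(m\Lambda)$ and
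  \begin{equation*}
    I(\sigma)=S(\bar\sigma)-S(\sigma)=\int D(\sigma(x)\|\bar\sigma)\dd x\ge0 .
  \end{equation*}
  As $A_q\sigma$ and $\sigma$ have the same mean, \eqref{eq:sieve} is equivalent to
  \begin{equation}\label{eq:sieveI}
    \E_qI(A_q\sigma)\le(1-\beta)I(\sigma)+O(\log\cL).
  \end{equation}

  \smallskip
  \noindent\textbf{Step 1: the case $d=1$ and $\bar\sigma\le2/m$.}
  Let $M=m\sigma$ and $\tau=\frac1m\tr$, so that $\bar M\le2$ and $\tau\bar M=1$. For a unit vector $v$, the trigonometric polynomial $\langle M(x)v,v\rangle$ is nonnegative with mean at most $2$, so its Fourier coefficients have modulus at most $2$. If $F$ is the Fej\'er kernel with coefficients $(1-|h|/\lceil\Lambda^3\rceil)_+$, it follows that
  \begin{equation}\label{eq:Mbounds}
    M\le5\Lambda,\qquad M\le F*M+\tfrac12 .
  \end{equation}

  We have $I(\sigma)=\int\tau(M\log M)\dd x-\tau(\bar M\log\bar M)$, and the last term is $O(1)$. For $t\geq0$, the difference between $t\log t$ and $\int_1^\infty(t-s)_+\frac{\dd s}s$ is at most $t+1$ in modulus. Hence
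  \begin{equation}\label{eq:layer}
    I(\sigma)=\int_1^{5\Lambda}g(s)\frac{\dd s}s+O(1),\qquad g(s)=\int_\T\tau\bigl((M(x)-s)_+\bigr)\dd x .
  \end{equation}
  The function $g$ is nonincreasing on $(0,\infty)$, is at most $1$, and vanishes beyond $5\Lambda$. The same formula holds for $I(A_q\sigma)$, with the function $g_q$ defined from $A_qM$.

  Let $B=Q/\cL^2$ and fix $s\ge1$. By functional calculus at each point, split $M=M_1+M_2$ with $M_1=\min(M,Bs)$ and $M_2=(M-Bs)_+$. By \eqref{eq:Mbounds},
  \begin{equation*}
    A_qM-s\le\bigl(A_q(F*M_1)-\tfrac s2\bigr)+A_q(F*M_2).
  \end{equation*}
  The last term is positive semidefinite, and its normalized trace has integral $g(Bs)$. Using \ref{M3} and the inequality $(t-\frac s2)_+\le\frac{t^2}{2s}$, we get
  \begin{equation*}
    g_q(s)\le g(Bs)+\frac1{2s}\int_\T\tau\bigl((A_q(F*M_1))^2\bigr)\dd x .
  \end{equation*}
  Expand the integral by Parseval's identity. The zero frequency contributes at most $4$, since $0\le\bar M_1\le\bar M\le2$. The other frequencies have size at most $\Lambda^3$. By \eqref{eq:primes}, their contribution has average
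  \begin{equation*}
    \lesssim\frac\cL Q\int_\T\tau(M_1^2)\dd x\le\frac\cL Q\,Bs=\frac s\cL .
  \end{equation*}
  Thus $\E_qg_q(s)\le g(Bs)+2/s+O(1/\cL)$. Integrating over $[1,5\Lambda]$ against $\dd s/s$ yields
  \begin{equation*}
    \E_qI(A_q\sigma)\le\int_B^\infty g(s)\frac{\dd s}s+O(1)\le\int_{(5\Lambda)^\beta}^{5\Lambda}g(s)\frac{\dd s}s+O(\log\cL),
  \end{equation*}
  where we used $g\le1$ and $(5\Lambda)^\beta\le5\cL^2B$. Since $g$ is nonincreasing, the last integral is at most $1-\beta$ times the integral over $[1,5\Lambda]$. Together with \eqref{eq:layer}, this proves \eqref{eq:sieveI}.

  \smallskip
  \noindent\textbf{Step 2: the case $d=1$.}
  Let $J$ be the least integer with $2^{1-J}\le(m\Lambda)^{-1}$, so that $J\lesssim\cL$. Let $P_j$ be the spectral projector of $\bar\sigma$ on $(2^{-j},2^{1-j}]$ for $1\le j<J$, and on $[0,2^{1-J}]$ for $j=J$. Pinching by these projectors fixes $\bar\sigma$ and commutes with $A_q$. By \eqref{eq:pinching}, it changes $I(\sigma)$ and $I(A_q\sigma)$ by at most $\log J$. We may therefore assume that $\sigma=\bigoplus_jp_j\sigma^{(j)}$ is block diagonal, where $p_j=\tr P_j\bar\sigma$ and empty blocks are omitted. Then
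  \begin{equation*}
    I(\sigma)=\sum_jp_jI(\sigma^{(j)}),\qquad I(A_q\sigma)=\sum_jp_jI(A_q\sigma^{(j)}).
  \end{equation*}
  For $j<J$, the mean of $\sigma^{(j)}$ has trace $1$ and its eigenvalues are within a factor $2$ of each other, so Step 1 applies to this block. For $j=J$, the argument giving \eqref{eq:Mbounds} shows that $A_q\sigma^{(J)}$ is at most $2\Lambda+1$ times its mean. By \ref{M2} and $p_J\le\Lambda^{-1}$, this block contributes $O(1)$ to $I(A_q\sigma)$. Summing over $j$ gives \eqref{eq:sieveI}.

  \smallskip
  \noindent\textbf{Step 3: the general case.}
  Let $G\subset G'$ and $C$ be closed subgroups of $\T^d$. As $\log A_{G+C}\sigma$ is invariant under $C$,
  \begin{equation*}
    S(A_{G+C}\sigma)-S(A_G\sigma)=\int_{\T^d}D\bigl(A_G\sigma(x)\,\big\|\,A_{G+C}\sigma(x)\bigr)\dd x .
  \end{equation*}
  By \ref{M1} and Jensen's inequality, applying $A_{G'}$ to both arguments cannot increase this integral. Hence
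  \begin{equation}\label{eq:submod}
    S(A_{G+C}\sigma)-S(A_G\sigma)\ge S(A_{G'+C}\sigma)-S(A_{G'}\sigma).
  \end{equation}
  Let $Z_i$ be the $i$-th coordinate circle and $C_i=Z_i\cap G_q$. Let $\sigma_i$ be the mean of $\sigma$ in the first $i$ variables, so that $\sigma_0=\sigma$ and $\sigma_d=\bar\sigma$. Apply \eqref{eq:submod} with $G=\sum_{l<i}C_l$, $G'=\sum_{l<i}Z_l$ and $C=C_i$, and sum over $i$. This gives
  \begin{equation}\label{eq:chain}
    S(A_q\sigma)-S(\sigma)\ge\sum_{i=1}^d\bigl(S(A_{C_i}\sigma_{i-1})-S(\sigma_{i-1})\bigr).
  \end{equation}
  The functions $\sigma_{i-1}$ do not depend on $q$. Freeze $x_{i+1},\dots,x_d$, and apply Step 2 to $\sigma_{i-1}/\tr\sigma_i$ as a function of $x_i$. The differences of entropies in \eqref{eq:sieve} are homogeneous of degree one in $\sigma$. So we can multiply by $\tr\sigma_i$ and integrate in the frozen variables, to obtain
  \begin{equation*}
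    \E_qS(A_{C_i}\sigma_{i-1})-S(\sigma_{i-1})\ge\beta\bigl(S(\sigma_i)-S(\sigma_{i-1})\bigr)-O(\log\cL).
  \end{equation*}
  Inserting this in \eqref{eq:chain} proves \eqref{eq:sieve}.
\end{proof}

\section{Lebesgue integrability}\label{sec:lebesgue}

We first treat bounded weights. Throughout this section $N$ is large in terms of $d$, and
\begin{equation*}
  0\le V\le1,\qquad\delta=\int_{\T^d}V\dd x>0 .
\end{equation*}
We will use the crude bound $\sum_{n\le N}\nu(n)\le(3\sqrt N)^d$ without comment.

\begin{proposition}[Small thresholds]\label{prop:small}
  If $0<\theta\le N^{-1/2}$, then for all $\eta>0$,
  \begin{equation*}
    \cN_N(V,\theta)\lesssim_\eta N^{1+\eta}\delta^2\theta^{-d}.
  \end{equation*}
\end{proposition}

\begin{proposition}[Large thresholds]\label{prop:large}
  If $\theta=N^{-\beta/2}$ with $0<\beta\le1$, then for all $\eta>0$,
  \begin{equation*}
    \cN_N(V,\theta)^\beta\lesssim_\eta N^\eta\delta^2\theta^{-d-2}.
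  \end{equation*}
\end{proposition}

The two bounds agree at $\theta=N^{-1/2}$.

\subsection{Small thresholds}

The splitting of $\Pi_n$ below, with the major arcs estimated on the Fourier side, comes from \cite{Bou93a,BD13}. The sum over $n$ lets us estimate the minor arcs by Parseval's identity.

\begin{proof}[Proof of Proposition~\ref{prop:small}]
  Let $R=c\,\theta N^{1-\eta}$, where $c=c(d,\eta)\le\frac12$ is small. Then $R\le\frac12\sqrt N$. Let $\mathfrak M\subset\T$ be the union of the arcs $\{|qt-a|\le R/N\}$ over the reduced fractions $a/q$ with $q\le R$; it is empty if $R<1$. These arcs are disjoint, and $|\mathfrak M|\le2R^2/N\le\frac12$. The Ramanujan sum of modulus $q$ at $j$ is at most $\gcd(q,j)$ in modulus. So for $0<|j|\le4dN$, the divisor bound and the choice of $c$ give
  \begin{equation*}
    |\widehat{\one_{\mathfrak M}}(j)|\le\frac{2R}N\sum_{q\le R}\frac{\gcd(q,j)}q\le\frac\theta4 .
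  \end{equation*}

  For $1\le n\le N$, let $L_n$ be the operator of convolution with
  \begin{equation*}
    \ell_n(x)=\int_{\T\setminus\mathfrak M}W(t,x)e(-nt)\dd t .
  \end{equation*}
  Its multiplier is $\chi_N(k)\bigl(\one_{|k|^2=n}-\widehat{\one_{\mathfrak M}}(n-|k|^2)\bigr)$, which is real because $\mathfrak M$ is symmetric. It is at least $\frac12$ if $|k|^2=n$, and at least $-\frac\theta4$ otherwise. Therefore
  \begin{equation*}
    \tfrac12V^{1/2}\Pi_nV^{1/2}\le V^{1/2}L_nV^{1/2}+\tfrac\theta4 .
  \end{equation*}
  By \eqref{eq:HS} and Parseval's identity in $t$,
  \begin{equation}\label{eq:smallHS}
    \cN_N(V,\theta)\le\frac{16}{\theta^2}\iint V(x)V(y)\sum_{n=1}^N|\ell_n(x-y)|^2\dd x\dd y\le\frac{16\delta^2}{\theta^2}\sup_x\int_{\T\setminus\mathfrak M}|W(t,x)|^2\dd t .
  \end{equation}

  For each $t$, Dirichlet's theorem provides $a,q$ as in Lemma~\ref{lem:weyl}. Let $s(t)$ be the least value of $\max(q,N|qt-a|)$ among such pairs. Then $s(t)>R$ outside $\mathfrak M$, and the set $\{s\le Y\}$ has measure at most $2Y^2/N$. Since $d\ge3$,
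  \begin{equation*}
    \int_{\T\setminus\mathfrak M}|W(t,x)|^2\dd t\lesssim\sum_{i\ge0}\frac{(2^iR)^2}N\Bigl(\frac N{2^iR}\Bigr)^d\lesssim N^{d-1}R^{2-d}\lesssim_\eta N^{1+(d-2)\eta}\theta^{2-d}.
  \end{equation*}
  We insert this in \eqref{eq:smallHS} and rename $\eta$.
\end{proof}

\subsection{Large thresholds}

Averages over prime moduli $q\geq\sqrt n$ are used in \cite{BD13} to approximate the kernel of $\Pi_n$. Here the primes may be far smaller, and they serve to approximate the eigenvectors of $\Pi_nV\Pi_n$.

\begin{proof}[Proof of Proposition~\ref{prop:large}]
  Let $m=\cN_N(V,\theta)$. We may assume $m\ge1$, and we note that $\log m\lesssim\log N$.

  Replace $V$ by its convolution with the product Fej\'er kernel of order $\lceil N^{d+2}\rceil$. This preserves $\delta$ and the bounds $0\le V\le1$. The Fourier coefficients at frequencies $|h|\le2\sqrt N$ change by $O(N^{-d-1})$, so each $\Pi_nV\Pi_n$ with $n\le N$ changes by less than $\frac12N^{-1/2}\le\frac\theta2$ in norm. Now $V$ is a trigonometric polynomial of degree $N^{O(1)}$, and there are orthonormal functions $u_1,\dots,u_m$ with
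  \begin{equation*}
    u_j\in E_{n_j},\qquad 1\le n_j\le N,\qquad\Pi_{n_j}Vu_j=\theta_ju_j,\qquad\theta_j>\tfrac\theta2 .
  \end{equation*}
  Set $Q=8\theta^{-1}(\log N)^2$, and let $q$ range over the primes in $(Q,2Q]$.

  \smallskip
  \noindent\textbf{Step 1: reduction modulo $q$.}
  For $a\in\F_q$, let $\Pi^q_a$ be the projector on the frequencies $k\in\Z^d$ with $|k|^2\equiv a\pmod q$. On $L^2(\T^d)$, define
  \begin{equation*}
    X_q=\sum_{a\in\F_q}\Pi^q_aV\Pi_a^q,\qquad P_q=\one_{(\theta/4,\infty)}(X_q).
  \end{equation*}
  Then $(X_q-\theta_j)u_j=(\Pi^q_{n_j}-\Pi_{n_j})Vu_j$. This is the part of $Vu_j$ on the frequencies for which $|k|^2-n_j$ is a nonzero multiple of $q$. These integers have size $N^{O(1)}$, and $\|Vu_j\|_{L^2}^2\le\langle Vu_j,u_j\rangle=\theta_j$. By \eqref{eq:primes},
  \begin{equation*}
    \E_q\|(X_q-\theta_j)u_j\|_{L^2}^2\lesssim\frac{\log N}Q\,\theta_j .
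  \end{equation*}
  On the range of $1-P_q$ we have $\theta_j-X_q\ge\theta_j/2$. Consequently
  \begin{equation}\label{eq:approx}
    \E_q\|(1-P_q)u_j\|_{L^2}^2\lesssim\frac{\log N}{Q\theta_j}\lesssim\frac1{\log N}.
  \end{equation}

  \smallskip
  \noindent\textbf{Step 2: the rank of $P_q$ on a coset.}
  For $g\in L^2(\T^d)$ and $x\in\T^d$, define $g^x\in\ell^2(\F_q^d)$ by $g^x(b)=q^{-d/2}g(x+b/q)$. Then $\int\|g^x\|^2\dd x=\|g\|_{L^2}^2$. We have $(Vg)^x=V_xg^x$, where $V_x$ is diagonal with entries $V(x+b/q)$. We also have $(\Pi^q_ag)^x=\pi_ag^x$, where $\pi_a$ projects on the characters $e(c\cdot b/q)$ with $|c|^2\equiv a$. By the functional calculus, for almost every $x$,
  \begin{equation*}
    (P_qg)^x=P_{q,x}\,g^x,\qquad P_{q,x}=\one_{(\theta/4,\infty)}\Bigl(\sum_a\pi_aV_x\pi_a\Bigr).
  \end{equation*}

  The matrix of $\pi_a$ is $q^{-1}\one_{b=b'}+\kappa_a(b-b')$, where
  \begin{equation*}
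    \kappa_a(b)=\frac1q\sum_{t\in\F_q\setminus\{0\}}e\Bigl(-\frac{at}q\Bigr)\cdot\frac1{q^d}\sum_{c\in\F_q^d}e\Bigl(\frac{t|c|^2+c\cdot b}q\Bigr).
  \end{equation*}
  As $q$ is odd, the Gauss sum over $c$ has modulus $q^{d/2}$. Parseval's identity in $a$ gives $\sum_a|\kappa_a(b)|^2\le q^{-d}$ for every $b$. Since $q^{-1}\le\theta/8$, it follows from \eqref{eq:HS} that
  \begin{equation}\label{eq:rank}
  \begin{split}
    \rank P_{q,x}&=\sum_a\cN\bigl(V_x^{1/2}\pi_aV_x^{1/2},\tfrac\theta4\bigr)\\
    &\le\frac{64}{\theta^2}\sum_{b,b'}V\Bigl(x+\frac bq\Bigr)V\Bigl(x+\frac{b'}q\Bigr)\sum_a|\kappa_a(b-b')|^2\le D_0\Bigl(\frac{A_qV(x)}\delta\Bigr)^2,
  \end{split}
  \end{equation}
  where
  \begin{equation*}
    D_0=64\,\theta^{-2}(2Q)^d\delta^2\lesssim(\log N)^{2d}\delta^2\theta^{-d-2}.
  \end{equation*}

  \smallskip
  \noindent\textbf{Step 3: an upper bound for the entropy.}
  Define
  \begin{equation*}
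    \sigma(x)=\frac1m\bigl(u_i(x)\overline{u_j(x)}\bigr)_{1\le i,j\le m},\qquad\rho=\tr\sigma=\frac1m\sum_j|u_j|^2,\qquad\mathfrak h=\int_{\T^d}\rho\log\rho\dd x\ge0 .
  \end{equation*}
  The matrix $\sigma(x)$ has rank at most one, and $\bar\sigma$ is $1/m$ times the identity. Thus
  \begin{equation}\label{eq:ends}
    S(\sigma)=-\mathfrak h,\qquad S(\bar\sigma)=\log m .
  \end{equation}
  By Jensen's inequality for the measure $\rho\dd x$, and by Theorem~\ref{thm:BD} applied to each $u_j$,
  \begin{equation}\label{eq:h}
    \mathfrak h\le\frac{d-1}2\log\int_{\T^d}\rho^{\frac{d+1}{d-1}}\dd x\le\eta\log N+O_\eta(1).
  \end{equation}

  The matrix $mA_q\sigma(x)$ is the Gram matrix of $u_1^x,\dots,u_m^x$. So $A_q\sigma(x)$ has the same nonzero eigenvalues as $\gamma_x=\frac1m\sum_ju_j^x(u_j^x)^*$, and its trace is $\rho_q(x)=A_q\rho(x)$. Let $\omega_q(x)=\tr((1-P_{q,x})\gamma_x)$. By \eqref{eq:approx},
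  \begin{equation}\label{eq:omega}
    \E_q\int_{\T^d}\omega_q\dd x=\frac1m\sum_j\E_q\|(1-P_q)u_j\|_{L^2}^2\lesssim\frac1{\log N}.
  \end{equation}

  Fix $x$ with $\rho_q(x)>0$. Let $p_1\ge\dots\ge p_m$ be the eigenvalues of $A_q\sigma(x)/\rho_q(x)$, and let $l=\rank P_{q,x}$. The trace of $P_{q,x}\gamma_x$ is at most the sum of the $l$ largest eigenvalues of $\gamma_x$, so $\sum_{i>l}p_i\le\omega_q(x)/\rho_q(x)$. Grouping the indices into $\{i\le l\}$ and $\{i>l\}$, we get
  \begin{equation*}
    -\sum_ip_i\log p_i\le\log2+\log(1+l)+\frac{\omega_q(x)}{\rho_q(x)}\log m .
  \end{equation*}
  By \eqref{eq:rank}, $1+l\le4(1+D_0)w(x)^2$, where $w=\frac12(1+A_qV/\delta)$ is a probability density. Multiplying by $\rho_q(x)$ and integrating gives
  \begin{equation*}
    S(A_q\sigma)\le\log\bigl(8(1+D_0)\bigr)+\int\rho_q\,(2\log w-\log\rho_q)\dd x+(\log m)\int\omega_q\dd x .
  \end{equation*}
  Gibbs' inequality and convexity give $\int\rho_q\log w\le\int\rho_q\log\rho_q\le\mathfrak h$, so the middle term is at most $\mathfrak h$. With \eqref{eq:omega}, we conclude that
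  \begin{equation}\label{eq:upper}
    \E_qS(A_q\sigma)\le\log(1+D_0)+\mathfrak h+O(1).
  \end{equation}

  \smallskip
  \noindent\textbf{Step 4: conclusion.}
  Theorem~\ref{thm:sieve} applies to $\sigma$ with $\Lambda=2\sqrt N$, because $\Lambda^\beta\le2\theta^{-1}\le Q$. By \eqref{eq:ends}, it gives
  \begin{equation*}
    \E_qS(A_q\sigma)\ge\beta\log m-\mathfrak h-O(\log\log N).
  \end{equation*}
  Comparing with \eqref{eq:upper} and using \eqref{eq:h}, we obtain
  \begin{equation*}
    m^\beta\lesssim_\eta N^{3\eta}\bigl(1+\delta^2\theta^{-d-2}\bigr).
  \end{equation*}
  It remains to absorb the term $1$. By H\"older's inequality and Theorem~\ref{thm:BD},
  \begin{equation*}
    \tfrac\theta2<\langle Vu_1,u_1\rangle\lesssim_\eta N^\eta\delta^{\frac2{d+1}}.
  \end{equation*}
  Hence $1\lesssim_\eta N^{(d+1)\eta}\delta^2\theta^{-d-1}\le N^{(d+1)\eta}\delta^2\theta^{-d-2}$. Renaming $\eta$ finishes the proof.
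\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
  Let $J=\lceil2d\log_2N\rceil$. For $1\le j\le J$, let $V_j$ be the indicator function of $\{2^{j-1}<f\le2^j\}$. Since $r\ge\frac32$, the integral of $f$ over $\{f>2^J\}$ is at most $2^{-J/2}\le N^{-d}$. As $\|u\|_{L^\infty}^2\le\nu(n)\|u\|_{L^2}^2$ on $E_n$, this part of $f$ contributes an operator of norm at most $1$ to $T_N(f)$. So does the part where $f\le1$. Hence
  \begin{equation*}
    T_N(f)\le2+\sum_{j=1}^J2^jT_N(V_j).
  \end{equation*}
  We may assume $K\ge4$. With $L=K/(2J)$ and $\theta_j=2^{-j}L$, the inequalities \eqref{eq:weyl} and \eqref{eq:HS} give
  \begin{equation*}
    \cN_N(f,K)\le\sum_{j=1}^Jm_j,\qquad m_j=\cN_N(V_j,\theta_j).
  \end{equation*}
  By Chebyshev's inequality, $\int V_j\dd x\le2^{-(j-1)r}\lesssim(\theta_j/L)^r$. Take $\eta=\epsilon/2$. We claim that
  \begin{equation}\label{eq:mj}
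    m_j\lesssim_\eta N^{1+\frac d2-r+\eta}L^{-2r}.
  \end{equation}
  There are three cases.
  \begin{itemize}
    \item If $\theta_j\ge1$, or if $V_j$ vanishes almost everywhere, then $m_j=0$.
    \item If $\theta_j\le N^{-1/2}$, Proposition~\ref{prop:small} gives $m_j\lesssim_\eta N^{1+\eta}L^{-2r}\theta_j^{2r-d}$. This implies \eqref{eq:mj} since $2r\ge d$.
    \item If $\theta_j=N^{-\beta/2}$ with $0<\beta<1$, Proposition~\ref{prop:large} gives
    \begin{equation*}
      m_j^\beta\le\Gamma\,\theta_j^{2r-d-2}=\Gamma\bigl(N^{1+\frac d2-r}\bigr)^\beta,\qquad\Gamma=C_\eta N^\eta L^{-2r}.
    \end{equation*}
    Since $K\ge N^\epsilon$, we have $\Gamma\le1$ for $N\ge N_0$. Hence $\Gamma^{1/\beta}\le\Gamma$, and \eqref{eq:mj} follows.
  \end{itemize}
  We sum \eqref{eq:mj} over $j$. The constants and the powers of $J$ are less than $N^{\epsilon/2}$ for $N\ge N_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
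  Normalize $\|f\|_{L^{d/2}}=1$. Then $\CC_f(n)\le\nu(n)\le(3\sqrt N)^d$ for $n\le N$, which settles the case $N<N_0$. For $N\ge N_0$, Theorem~\ref{thm:density} with $r=\frac d2$ gives
  \begin{equation*}
    \sum_{n=1}^N\CC_f(n)^d\le N^{1+d\epsilon}+d\int_{N^\epsilon\le K\le(3\sqrt N)^d}\cN_N(f,K)K^{d-1}\dd K\lesssim_\epsilon N^{1+d\epsilon}.
  \end{equation*}
  For the last assertion, use this bound with $\epsilon/d$ in place of $\epsilon$. By Chebyshev's inequality, $\CC_f(n)>n^\epsilon$ for at most $O_\epsilon(N^{1+\epsilon-d\epsilon})=O_\epsilon(N^{1-\epsilon})$ integers $n\in(N/2,N]$. It remains to sum over dyadic intervals.
\end{proof}

\section{Sobolev regularity}\label{sec:sobolev}

As in \cite[Section 8]{BGSZ}, the smoothness of $f$ pays for the loss at high frequencies, and the low frequencies only see lower-dimensional clusters of lattice points. The clustering goes back to Jarn\'ik \cite{Jar} and Connes \cite{Con}. In dimension $d-1$, the decoupling exponent is exactly $\frac{2d}{d-2}$, which leads to the following lemma.

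\begin{lemma}\label{lem:low}
  There is $c_d>0$ with the following property. Let $H$ be an integer with $1\le H\le c_dn^{\frac1{2d+2}}$, and let $g$ have Fourier support in $[-H,H]^d$. Then, for all $u\in E_n$ and $\eta>0$,
  \begin{equation*}
    \biggl|\int_{\T^d}|u|^2g\dd x\biggr|\lesssim_\eta H^\eta\|g\|_{L^{d/2}}\|u\|_{L^2}^2 .
  \end{equation*}
\end{lemma}

\begin{proof}
  Tile $\Z^d$ by cubes $B$ of side $H$, and write $u=\sum_Bu_B$ accordingly. The integral of $u_B\overline{u_{B'}}g$ vanishes unless $B$ and $B'$ are equal or adjacent. By H\"older's inequality, it suffices to show that
  \begin{equation}\label{eq:cube}
    \|u_B\|_{L^{\frac{2d}{d-2}}}\lesssim_\eta H^\eta\|u_B\|_{L^2}.
  \end{equation}

  Two frequencies $k,k_0$ of $u_B$ satisfy $|(k-k_0)\cdot k_0|=\frac12|k-k_0|^2\lesssim H^2$. So the convex hull of the Fourier support of $u_B$ has volume $\lesssim H^{d+1}/\sqrt n$. If $c_d$ is small, this is less than $1/d!$, the least volume of a nondegenerate lattice simplex. The affine hull of the support therefore has dimension $j\le d-1$.

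  If $j\le1$, there are at most two frequencies and \eqref{eq:cube} is clear. Otherwise the frequencies lie on the sphere circumscribed, within their affine hull, about a lattice $j$-simplex with edges of length $O(H)$. The Gram determinant of the edges at a vertex is a positive integer, so this sphere has radius $\lesssim H^{O(1)}$ by Cramer's rule. Since $\frac{2(j+1)}{j-1}\ge\frac{2d}{d-2}$, Theorem~\ref{thm:BD} gives \eqref{eq:cube}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sobolev}]
  Normalize $\|f\|_{W^{s,d/2}}=1$. For $H$ a power of $2$, let $f_H$ be obtained from $f$ by applying the Fourier multiplier $\prod_i\chi(k_i/H)$. Its Fourier support lies in $[-2H,2H]^d$, and $\|f-f_H\|_{L^{d/2}}\lesssim_sH^{-s}$.

  Let $N$ be a large power of $2$, and let $H$ be the largest power of $2$ with $2H\le c_d(N/2)^{\frac1{2d+2}}$. Write $f_H$ as the sum of $f_1$ and the differences $f_{H'}-f_{H'/2}$ over dyadic $2\le H'\le H$. Applying Lemma~\ref{lem:low} with $\eta=s/2$ to each term gives
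  \begin{equation*}
    \biggl|\int_{\T^d}|u|^2f_H\dd x\biggr|\lesssim_s\|u\|_{L^2}^2,\qquad\forall n\in(N/2,N],\ \forall u\in E_n .
  \end{equation*}

  The remainder $g=|f-f_H|$ satisfies $\|g\|_{L^{d/2}}\le C_s/K$ with $K=N^{\frac s{2d+2}}$. Apply Theorem~\ref{thm:density} to $Kg/C_s$, with $r=\frac d2$ and $\epsilon=\frac s{8d}$. The number of $n\in[1,N]$ with $\CC_g(n)>C_s$ is then at most
  \begin{equation*}
    N^{1+\frac s{8d}-\frac{sd}{2d+2}}\le N^{1+\frac s{24}-\frac{3s}8}=N^{1-\frac s3}.
  \end{equation*}
  All other $n\in(N/2,N]$ satisfy $\CC_f(n)\lesssim_s1$. We let $\mathcal E$ consist of the exceptions in each interval $(N/2,N]$, together with the $O_s(1)$ integers below the first interval considered.
\end{proof}

\end{document}
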